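\documentclass[a4paper,10pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\bs}{\bar{\sigma}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sp}{Sp}

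\title[Positivity of Chern numbers on hyperk\"ahler 4-folds]
{Atiyah classes and positivity of Chern numbers \\ on hyperk\"ahler 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The monomial Chern numbers of a compact irreducible hyperk\"ahler manifold are
expected to be positive. In dimension four this amounts to the positivity of the
Euler characteristic $e$, for which the bounds of Guan allow values down to
$-120$. We prove the inequality $(b_3+12)(e+216)\leqslant 6480$, which is an
equality for both known deformation types. It follows that every hyperk\"ahler
4-fold has $b_3\leqslant 12$ and $e\geqslant 48$. This settles the positivity
conjecture in dimension four, with no assumption on the second Betti number.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Chern numbers of hyperk\"ahler manifolds}
A compact K\"ahler manifold $X$ is called (irreducible) \emph{hyperk\"ahler} when
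it is simply connected and $H^0(X,\Omega_X^2)$ is spanned by a symplectic form
$\sigma$. Its odd Chern classes vanish rationally. The remaining Chern numbers
were computed in low dimensions by Ellingsrud, G\"ottsche and Lehn \cite{EGL} for
Hilbert schemes of $K3$ surfaces, and by Sawon \cite{Saw1} and
Nieper-Wi{\ss}kirchen \cite{NW} for generalized Kummer varieties. All of them
turned out to be positive. This led to the following statement, which was posed
as a question in \cite{NW} and by Oberdieck, Song and Voisin \cite[\S 4]{OSV},
and is part of a conjecture of Beckmann and Song \cite{BS}.

\begin{conj}\label{conj}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$. For any partition
$n=k_1+\cdots+k_r$, we have
$$\int_X c_{2k_1}(X)\cdots c_{2k_r}(X)>0. $$
\end{conj}

The first nontrivial case is $n=2$. Write $e$ for the topological Euler
characteristic and $b_i$ for the Betti numbers. The Riemann-Roch formula and a
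relation of Salamon \cite{Sal} give
$$\int_X c_4(X)=e=48+12b_2-3b_3, \qquad \int_X c_2(X)^2=720+\frac{e}{3}, $$
so the problem is to bound the odd cohomology. Guan \cite{Gu} showed that
$(b_2,b_3)$ belongs to a list of $53$ pairs. His list implies
$e\geqslant -120$, but $20$ of its members have $e\leqslant 0$.

There has been much recent progress on 4-folds with larger $b_2$. Fu, Wang and
Zheng \cite{FWZ} proved that $b_2=23$ characterizes the deformations of
$\Hilb^2(K3)$. Following the proof of the hyperk\"ahler SYZ conjecture
\cite{EMau, OAI}, a classification of all hyperk\"ahler manifolds with
$b_2\geqslant 5$ has been announced by Engel and Marquand \cite{EMar}. It starts
from an isotropic class in $H^2(X,\BQ)$, which cannot exist if $b_2=3$ and need
not exist if $b_2=4$. Of the $20$ pairs above, $19$ have $b_2\leqslant 4$.

\subsection{Positivity in dimension four}
Our main result is an inequality between $b_3$ and $e$.

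\begin{thm}\emph{(Theorem \ref{thm on main ineq}, \ref{thm on positivity})}
\label{intro thm on ineq}
Any hyperk\"ahler 4-fold satisfies
$$(b_3+12)(e+216)\leqslant 6480. $$
Equality holds if and only if $(b_2,b_3)=(23,0)$ or $(7,8)$.
\end{thm}

The two cases of equality are the Betti numbers of $\Hilb^2(K3)$ and of the
generalized Kummer 4-fold. As it stands, the inequality bounds $e$ from above.
Together with Salamon's relation it rules out all large values of $b_3$, and so
it also gives a lower bound.

\begin{thm}\emph{(Theorem \ref{thm on positivity})}\label{intro thm on positivity}
Let $X$ be a hyperk\"ahler 4-fold. Then $b_3\leqslant 12$, and $b_3\leqslant 8$
if $b_2\geqslant 4$. Moreover
$$\int_X c_4(X)\geqslant 48, \qquad \int_X c_2(X)^2\geqslant 736. $$
In particular, Conjecture \ref{conj} is true in dimension four.
\end{thm}

This reduces Guan's list from $53$ pairs to $17$ (Corollary \ref{cor on list}).
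The proof does not use Lagrangian fibrations, and it is independent of
\cite{EMar, EMau, FWZ, OAI}. We do not prove Conjecture \ref{conj} in higher
dimensions, and we do not decide whether 4-folds with $b_2\leqslant 4$ exist.

\subsection{A Hodge index inequality}
Contracting the square of the Atiyah class of a vector bundle $E$ with the
symplectic form gives its \emph{Casimir class}
$$C_E\in H^2(X,\End E). $$
If $\tr C_E\neq 0$, we define a number $\kappa(E)$ by the equation
$\tr(C_E^2)=\kappa(E)(\tr C_E)^2$ in $H^4(X,\oO_X)$.

\begin{thm}\emph{(Theorem \ref{thm on index ineq})}\label{intro thm on index}
Let $X$ be a hyperk\"ahler 4-fold, and let $E$ be the complexification of the
bundle associated with an irreducible real representation of the holonomy group.
If $\tr C_E\neq 0$, then $\kappa(E)$ is real and
$$\big(\rk E+h^1(X,E)\big)\,\kappa(E)\leqslant 1. $$
\end{thm}

The proof compares $C_E$ with a second class in $H^2(X,\End E)$, built from a
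symplectic basis of $H^1(X,E)$. The product of the two classes vanishes, because
Atiyah classes act trivially on cohomology. On the other hand, the Serre duality
form is negative definite on real, symmetric, traceless classes.

We apply this to the rank $5$ summand $V$ of $\Omega_X^2$, which has
$h^1(X,V)=b_3/2$. The Bianchi identity expresses $\kappa(V)$ in Chern numbers
(Proposition \ref{prop on kappa}):
$$\kappa(V)=\frac{216+e}{3024-e}. $$
The inequality of Theorem \ref{intro thm on ineq} follows.

The calculus of Atiyah classes used here comes from Rozansky-Witten theory
\cite{RoW}, in the form given by Kapranov \cite{Ka} and Roberts and Willerton
\cite{RW}. The conversion of contractions into Chern numbers follows Hitchin and
Sawon \cite{HS}. The Hodge theory of \S \ref{sect on harmonic} is a special case
of Verbitsky's theory of hyperholomorphic bundles \cite{V2}. The closest earlier
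inequality is that of Guan \cite{Gu}, extended to higher dimensions in
\cite{BS, Saw2}. It has the shape of Theorem \ref{intro thm on index} with the
tangent bundle in place of $E$ (Remark \ref{rmk on guan}). It is proved in the
ordinary cohomology of $X$, whereas our argument takes place in the cohomology of
a rank $14$ bundle which is not a bundle of differential forms.

\subsection{Notation and convention}
From now on, $X$ is a hyperk\"ahler 4-fold, not necessarily projective, and $T$
is its holomorphic tangent bundle. We write $c_2^2$ and $c_4=e$ for its Chern
numbers, and $s_k(F)=k!\ch_k(F)$ for a vector bundle $F$. Coherent cohomology is
computed by Dolbeault forms. Products combine the wedge product with the
composition or the action of endomorphisms. Repeated tensor indices are summed.
An identity with free indices is an identity in the cohomology of the bundle
indicated by those indices.

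\section{Definitions and known results}

\subsection{Betti numbers}
By \cite{Bea}, we have $b_1=0$ and
$$H^*(X,\oO_X)=\BC[\bs]/(\bs^3). $$
So $\chi(\oO_X)=3$, and the Riemann-Roch formula reads
\begin{equation}\label{equ on RR}
3c_2^2-c_4=2160.
\end{equation}
We use the following two results.

\begin{thm}\emph{(\cite{Sal}, \cite{V1})}\label{thm on SV}
We have $b_3+b_4=46+10b_2$. The cup product
$\Sym^2H^2(X,\BQ)\to H^4(X,\BQ)$ is injective.
\end{thm}

The next lemma collects standard consequences, cf.~\cite{Gu}.

\begin{lem}\label{lem on betti}
We have
$$e=48+12b_2-3b_3, \qquad 3\leqslant b_2\leqslant 23, \qquad b_3\leqslant 62+4b_2. $$
In particular, $e\leqslant 324$.
\end{lem}
\begin{proof}
The first formula follows from $e=2+2b_2-2b_3+b_4$ and Theorem \ref{thm on SV}.
The classes $\sigma$, $\bs$ and a K\"ahler class are linearly independent, so
$b_2\geqslant 3$. By Theorem \ref{thm on SV} again,
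$$0\leqslant b_3\leqslant 46+10b_2-\frac{b_2(b_2+1)}{2}=\frac{(23-b_2)(b_2+4)}{2}. $$
This gives $b_2\leqslant 23$. The right hand side is less than $62+4b_2$, since
the difference is $\frac12(b_2^2-11b_2+32)>0$.
\end{proof}

\subsection{Holonomy bundles}
We fix a Ricci-flat K\"ahler metric on $X$. Its holonomy group is the compact
group $\Sp(2)$ \cite{Bea}. Let $I,J,K$ be the parallel complex structures, where
$I$ is the given one, and normalize $\sigma=\omega_J+\sqrt{-1}\,\omega_K$. The
metric identifies the holonomy algebra with the subbundle
$\mathfrak{sp}(2)\subset \Lambda^2T^*_{\BR}X$ of real 2-forms which are invariant
under $I$, $J$ and $K$.

\begin{defi}
A \emph{real holonomy bundle} is a bundle $E=E_{\BR}\otimes_{\BR}\BC$, where
$E_{\BR}$ is the Euclidean vector bundle associated with an orthogonal
representation of $\Sp(2)$. We call $E$ \emph{irreducible} if the representation
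is irreducible over $\BR$.
\end{defi}

Such a bundle carries the Levi-Civita connection. By the symmetry of the Riemann
tensor, its curvature $\Theta_E$ is a section of
$\mathfrak{sp}(2)\otimes\mathfrak{so}(E_{\BR})$. In particular $\Theta_E$ has
type $(1,1)$, so $E$ is holomorphic. The metric extends to a holomorphic
symmetric bilinear form $g$ on $E$.

\begin{example}\label{exam on V}
The vector representation of $\Sp(2)\cong\mathrm{Spin}(5)$ gives an irreducible
real holonomy bundle $V$ of rank $5$, and there is a parallel decomposition
$$\Omega^2_X\cong \oO_X\cdot\sigma\oplus V. $$
As $h^{0,1}=h^{0,3}=0$, we get
$$h^1(X,V)=h^{2,1}=\frac{b_3}{2}. $$
If $\pm x_1,\pm x_2$ are the Chern roots of $T$, those of $V$ are $0$ and
$\pm x_1\pm x_2$.
\end{example}

\subsection{Atiyah classes}
Let $F$ be a Hermitian holomorphic vector bundle on $X$. In local holomorphic
coordinates, we write the curvature of its Chern connection as
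$$\Theta_F=dz^i\wedge A_i. $$
The $\End F$-valued $(0,1)$-forms $A_i$ are the components of a Dolbeault
representative of the Atiyah class in $H^1(X,\End F\otimes\Omega_X)$. Note that
\begin{equation}\label{equ on theta2}
\Theta_F^2=-\,dz^i\wedge dz^j\wedge A_iA_j.
\end{equation}
Write $\sigma=\frac12\sigma_{ij}\,dz^i\wedge dz^j$ and let $(\sigma^{ij})$ be the
inverse of the matrix $(\sigma_{ij})$. For $F=T$, we define $(0,1)$-forms
$R^p_{ij}$ and $R_{mij}$ by
$$A_i(\partial_j)=R^p_{ij}\,\partial_p, \qquad R^p_{ij}=\sigma^{pm}R_{mij}. $$

\begin{lem}\emph{(cf.~\cite{Ka})}\label{lem on atiyah}
The following hold.
\begin{enumerate}
\item For any $\xi\in H^q(X,F)$, we have $A_i\,\xi=0$ in
$H^{q+1}(X,F\otimes\Omega_X)$.
\item We have $A_iA_j+A_jA_i=R^p_{ij}A_p$ in
$H^2(X,\End F\otimes\Omega_X^{\otimes 2})$.
\item The tensor $R_{mij}$ is symmetric in all three indices.
\end{enumerate}
\end{lem}
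\begin{proof}
We have $\Theta_F=\bar\partial\,\nabla^{1,0}+\nabla^{1,0}\bar\partial$. So
$\Theta_F\wedge\xi=\bar\partial(\nabla^{1,0}\xi)$ for a $\bar\partial$-closed form
$\xi$, which proves (1). For (2), apply (1) to the bundle
$\End F\otimes\Omega_X$ and the class $(A_j)$. The curvature acts on $\End F$ by
the commutator, which on forms of degree one gives $A_iA_j+A_jA_i$. Its action on
$\Omega_X$ gives $-R^p_{ij}A_p$. Finally, $R_{mij}$ is symmetric in $i,j$ because
the metric is K\"ahler, and in $m,j$ because $\sigma$ is parallel.
\end{proof}

\begin{defi}\label{def of casimir}
The \emph{Casimir class} of $F$ is
$$C_F:=\sigma^{ij}A_iA_j\in H^2(X,\End F). $$
If $\tr C_F\neq 0$, it is a non-zero multiple of $\bs$ and its square spans
$H^4(X,\oO_X)$. In this case we define $\kappa(F)\in\BC$ by
$$\tr(C_F^2)=\kappa(F)\,(\tr C_F)^2. $$
\end{defi}

\section{A Hodge index inequality}

\subsection{Harmonic forms}\label{sect on harmonic}
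Let $E$ be a real holonomy bundle. We consider the $\bar\partial$-Laplacian
$\Delta$ on sections of
$$\Lambda^{0,*}\otimes_{\BC}E=\Lambda^{0,*}\otimes_{\BR}E_{\BR}. $$

\begin{lem}\emph{(cf.~\cite{V2})}\label{lem on commute}
For any parallel $\BR$-linear endomorphism $\varphi$ of $\Lambda^{0,*}$, the
operator $\varphi\otimes\id_{E_{\BR}}$ commutes with $\Delta$.
\end{lem}
\begin{proof}
The canonical bundle has a parallel trivialization. Hence $\Lambda^{0,*}$ is the
spinor bundle, and $\sqrt2(\bar\partial+\bar\partial^*)$ is the Dirac operator
twisted by $E$ \cite{Hi}. Write locally $\Theta_E=\sum_\ell\eta_\ell\otimes M_\ell$
with $\eta_\ell\in\mathfrak{sp}(2)$ and $M_\ell\in\mathfrak{so}(E_{\BR})$. The
scalar curvature is zero, so the Lichnerowicz formula \cite[Thm.~II.8.17]{LM}
reads
$$2\Delta=\nabla^*\nabla+\sum_\ell \mathrm{cl}(\eta_\ell)\otimes M_\ell, $$
where $\mathrm{cl}$ is Clifford multiplication. Up to a real constant,
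$\mathrm{cl}(\eta_\ell)$ is the action on spinors of the element $\eta_\ell$ of
the holonomy algebra. A parallel endomorphism commutes with this action and with
$\nabla^*\nabla$.
\end{proof}

For a complex differential form $\alpha$, we put
$$\rho(\alpha):=\overline{J^*\alpha}, $$
where $J^*$ denotes the pointwise action of $J$ on all arguments. This is a
parallel, antilinear, isometric automorphism of the exterior algebra. Both $J^*$
and complex conjugation exchange the types $(p,q)$ and $(q,p)$, so $\rho$
preserves types. It fixes $\sigma$, $\bs$ and every form in $\mathfrak{sp}(2)$.
We extend it to $E$-valued forms by the identity of $E_{\BR}$.

By Lemma \ref{lem on commute}, $\rho$ preserves the space of harmonic forms, and
so it commutes with the orthogonal projection onto this space. We let $\rho$ act
on $H^*(X,E)$ through harmonic representatives, and we call a class \emph{real}
if it is fixed. The class of a $\bar\partial$-closed form is represented by its
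harmonic projection. Therefore
\begin{equation}\label{equ on rho}
\rho[\alpha]=[\rho(\alpha)] \quad\text{whenever $\alpha$ and $\rho(\alpha)$ are
both $\bar\partial$-closed.}
\end{equation}
Applying this to products of harmonic forms, we see that $\rho$ is compatible
with cup products. It is also compatible with parallel maps defined over $\BR$,
such as $g$ and the trace.

\begin{lem}\label{lem on C real}
The class $C_E$ is real, and it is symmetric with respect to $g$.
\end{lem}
\begin{proof}
We have $dz^i\wedge dz^j\wedge\sigma=-\frac12\sigma^{ij}\sigma^2$. So
\eqref{equ on theta2} gives an equality of forms
$$\Theta_E^2\wedge\sigma=\tfrac12\,(\sigma^{ij}A_iA_j)\wedge\sigma^2. $$
Since $\rho$ fixes $\Theta_E$ and $\sigma$, it fixes the $(0,2)$-form
$\sigma^{ij}A_iA_j$. Hence $C_E$ is real by \eqref{equ on rho}. In an orthonormal
frame of $E_{\BR}$, the $A_i$ are skew-symmetric matrices of 1-forms. Thus
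$(A_iA_j)^t=-A_jA_i$, and so $C_E^t=C_E$.
\end{proof}

\subsection{Serre duality forms}
For $a,a'\in H^1(X,E)$, we define $\psi(a,a')\in\BC$ by
$$g(a,a')=\psi(a,a')\,\bs\in H^2(X,\oO_X). $$

\begin{lem}\label{lem on symplectic}
The form $\psi$ is alternating and non-degenerate, and
$\psi(\rho a,\rho a')=\overline{\psi(a,a')}$. In particular, $h^1(X,E)$ is even.
\end{lem}
\begin{proof}
It is alternating because $g$ is symmetric and the classes have degree one. The
wedge product with $\bs$ is a parallel isomorphism
$\Lambda^{0,1}\to\Lambda^{0,3}$. By Lemma \ref{lem on commute}, it induces an
isomorphism $H^1(X,E)\to H^3(X,E)$. Non-degeneracy now follows from Serre
duality. The last formula follows from $\rho(\bs)=\bs$.
\end{proof}

Let $W\subset\End E$ be the parallel summand of symmetric traceless
endomorphisms. It is a real holonomy bundle, whose metric is the trace form.

\begin{prop}\label{prop on definite}
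Assume that $E$ is irreducible, and let $\xi\in H^2(X,W)$ be real. Then
$$\tr(\xi^2)=-\lambda\,\bs^2 \quad\text{for some real number } \lambda\geqslant 0, $$
and $\lambda=0$ if and only if $\xi=0$.
\end{prop}
\begin{proof}
We identify $\xi$ with its harmonic representative. There is a parallel splitting
$$\Lambda^{0,2}=\BC\bs\oplus\Lambda^{0,2}_0, $$
where $\Lambda_0^{0,2}$ is the kernel of the wedge product with $\bs$. Write
$\xi=\bs\otimes s+\xi_0$ accordingly. By Lemma \ref{lem on commute}, the section
$s$ of $W$ is harmonic. The holonomy algebra acts trivially on $\Lambda^{0,0}$,
so the Lichnerowicz formula gives $\nabla^*\nabla s=0$, and $s$ is parallel. The
eigenspaces of a parallel symmetric endomorphism of $E_{\BR}$ are invariant under
holonomy, so such an endomorphism is a scalar. As $s$ is traceless, we get $s=0$.

Now fix a point of $X$, and split its real tangent space into two orthogonal
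quaternionic lines. This gives a basis $\theta^1,\dots,\theta^4$ of
$\Lambda^{0,1}$ with
$$\rho\theta^1=\theta^2,\quad \rho\theta^2=-\theta^1,\quad
\rho\theta^3=\theta^4,\quad \rho\theta^4=-\theta^3,\qquad
\bs=\pm(\theta^{12}+\theta^{34}), $$
where $\theta^{ij}=\theta^i\wedge\theta^j$. The $\rho$-fixed elements of
$\Lambda_0^{0,2}$ are
$$\alpha=u(\theta^{12}-\theta^{34})+z\theta^{13}+\bar z\theta^{24}
+w\theta^{14}-\bar w\theta^{23}, \qquad u\in\BR,\ z,w\in\BC, $$
and they satisfy
$$\alpha\wedge\alpha=-(u^2+|z|^2+|w|^2)\,\bs^2. $$
The components of $\xi$ in an orthonormal basis of $W_{\BR}$ are of this form.
Hence $\tr(\xi^2)=-f\,\bs^2$ as forms, for a function $f\geqslant0$ which
vanishes exactly where $\xi$ does. Integrating against $\sigma^2$ shows that
$\lambda$ is the mean value of $f$.
\end{proof}

\subsection{The inequality}
We can now bound $\kappa(E)$.

\begin{thm}\label{thm on index ineq}Let $E$ be an irreducible real holonomy bundle with $\tr C_E\neq0$. Then
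$\kappa(E)$ is real and
$$\big(\rk E+h^1(X,E)\big)\,\kappa(E)\leqslant 1. $$
\end{thm}
\begin{proof}
Put $C=C_E$, $h=h^1(X,E)$ and $N=\rk E+h$. By Lemma \ref{lem on C real}, we have
$\tr C=c\,\bs$ for some $c\in\BR\setminus\{0\}$.

For $a,a'\in H^1(X,E)$, we regard $a\otimes a'$ as a class in $H^2(X,\End E)$ by
means of $g$. In an orthonormal frame it is the column vector $a$ times the
transpose of $a'$. For any $a''\in H^1(X,E)$, we have
\begin{equation}\label{equ on rank one}
(a\otimes a')^t=-a'\otimes a, \quad \tr(a\otimes a')=\psi(a,a')\,\bs, \quad
(a\otimes a')\,a''=\psi(a',a'')\,\bs\,a.
\end{equation}
By Lemma \ref{lem on symplectic}, there is a symplectic basis $a_k,a_k'$
$(1\leqslant k\leqslant h/2)$ of $H^1(X,E)$, with $\psi(a_k,a'_l)=\delta_{kl}$.
Define
$$B:=\sum_{k}\big(a_k\otimes a_k'-a_k'\otimes a_k\big)\in H^2(X,\End E), $$
which is zero if $h=0$. This class does not depend on the symplectic basis. Since
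$\rho$ takes symplectic bases to symplectic bases, $B$ is real. By
\eqref{equ on rank one}, it is symmetric, it has trace $h\,\bs$, and
$Ba=-\bs\,a$ for all $a\in H^1(X,E)$. On the other hand, $Ca=0$ for all such $a$
by Lemma \ref{lem on atiyah} (1). Therefore
$$B^2=-\bs\,B, \qquad CB=0. $$
It follows that the class $P:=B+\bs\cdot\id_E$ satisfies
$$\tr P=N\,\bs, \qquad P^2=\bs\,P, \qquad CP=\bs\,C. $$

Now consider
$$\xi:=N\,C-c\,P. $$
It is real, symmetric and traceless, so it is a real class in $H^2(X,W)$. We
compute
\begin{align*}
\tr(\xi^2)&=N^2\tr(C^2)-2Nc\tr(CP)+c^2\tr(P^2) \\
&=\big(N^2c^2\kappa(E)-2Nc^2+Nc^2\big)\,\bs^2 \\
&=Nc^2\big(N\kappa(E)-1\big)\,\bs^2.
\end{align*}
By Proposition \ref{prop on definite}, the coefficient of $\bs^2$ is real and
non-positive. This proves the theorem.
\end{proof}

\section{Casimir classes and Chern numbers}

\subsection{A trace formula}
For $\gamma\in H^4(X,\oO_X)$, we put
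$$\langle\gamma\rangle:=\frac{1}{(2\pi)^4}\int_X\frac{\sigma^2}{2}\wedge\gamma. $$
This defines an isomorphism $H^4(X,\oO_X)\cong\BC$. For a holomorphic vector
bundle $F$, let
$$t^F_{ij}:=\tr(A_iA_j), \qquad
\gamma_F:=\sigma^{ik}\sigma^{jl}\,t^F_{ij}\,t^T_{kl}\in H^4(X,\oO_X). $$
The tensor $t^F_{ij}$ is skew-symmetric. By \eqref{equ on theta2}, its class in
$H^2(X,\Omega_X^2)$ is a fixed non-zero multiple of $s_2(F)$.

The following identities are instances of the graph calculus of
\cite{HS, Saw1}. We derive them directly, since the signs matter.

\begin{prop}\label{prop on trace}
For any holomorphic vector bundle $F$ on $X$, we have
\begin{align}
\int_X s_2(F)\,s_2(T)&=\big\langle\tr C_F\cdot\tr C_T-2\gamma_F\big\rangle,
\label{equ on s2s2}\\
\int_X s_4(F)&=\big\langle 3\tr(C_F^2)-\tfrac12\gamma_F\big\rangle.
\label{equ on s4}
\end{align}
Moreover, $\tr(C_T^2)=\gamma_T$.
\end{prop}
\begin{proof}
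We start with the tangent bundle. By Lemma \ref{lem on atiyah} (3),
\begin{equation}\label{equ on tT}
t^T_{mn}=R^k_{mj}R^j_{nk}=\sigma^{ki}\sigma^{jl}R_{imj}R_{lnk}
=-\sigma^{ik}\sigma^{jl}R_{mij}R_{nkl}.
\end{equation}
Hence the matrix of $C_T$ is
$$(C_T)^p_n=\sigma^{ik}R^p_{ij}R^j_{kn}
=\sigma^{pm}\sigma^{ik}\sigma^{jl}R_{mij}R_{nkl}=-\sigma^{pm}t^T_{mn}. $$
This gives the last assertion:
$$\tr(C_T^2)=\sigma^{pm}t^T_{mn}\,\sigma^{nq}t^T_{qp}
=\sigma^{pm}\sigma^{qn}\,t^T_{pq}\,t^T_{mn}=\gamma_T. $$

Next, a check in Darboux coordinates shows that
$$dz^i\wedge dz^j\wedge dz^k\wedge dz^l=\epsilon^{ijkl}\,\frac{\sigma^2}{2},
\qquad \epsilon^{ijkl}:=\sigma^{ij}\sigma^{kl}-\sigma^{ik}\sigma^{jl}
+\sigma^{il}\sigma^{jk}. $$
So Chern-Weil theory and \eqref{equ on theta2} give
$$\int_X s_2(F)\,s_2(T)=\big\langle\epsilon^{ijkl}\,t^F_{ij}\,t^T_{kl}\big\rangle,
\qquad \int_X s_4(F)=\big\langle\epsilon^{ijkl}\tr(A_iA_jA_kA_l)\big\rangle. $$
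Expanding the first expression proves \eqref{equ on s2s2}.

For the second, the $A_i$ have odd degree, so
$\tr(A_iA_jA_kA_l)=-\tr(A_lA_iA_jA_k)$. Consequently
\begin{equation}\label{equ on nested}
\sigma^{il}\sigma^{jk}\tr(A_iA_jA_kA_l)=\tr(C_F^2).
\end{equation}
With $Y:=\sigma^{ik}\sigma^{jl}\tr(A_iA_jA_kA_l)$, we obtain
$$\int_X s_4(F)=\big\langle 2\tr(C_F^2)-Y\big\rangle. $$
To find $Y$, we evaluate
$$Z:=\sigma^{ik}\sigma^{jl}\tr\big((A_iA_j+A_jA_i)(A_kA_l+A_lA_k)\big) $$
in two ways. Expanding the product and using \eqref{equ on nested} gives
$Z=2Y+2\tr(C_F^2)$. By Lemma \ref{lem on atiyah} (2) and \eqref{equ on tT}, we
also have
\begin{align*}
Z&=\sigma^{ik}\sigma^{jl}\tr\big(R^p_{ij}A_p\,R^q_{kl}A_q\big)
=-\sigma^{ik}\sigma^{jl}R^p_{ij}R^q_{kl}\,t^F_{pq} \\
&=\sigma^{pm}\sigma^{qn}\,t^T_{mn}\,t^F_{pq}=\gamma_F.
\end{align*}
Thus $Y=\frac12\gamma_F-\tr(C_F^2)$, which proves \eqref{equ on s4}.
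\end{proof}

\subsection{The rank five bundle}
We apply these formulas to the bundle $V$ of Example \ref{exam on V}.

\begin{prop}\label{prop on kappa}
The traces of $C_T$ and $C_V$ are non-zero, and
$$\kappa(T)=\frac{432-e}{3024-e}, \qquad \kappa(V)=\frac{216+e}{3024-e}. $$
\end{prop}
\begin{proof}
In terms of Chern roots, $c_2(X)=-(x_1^2+x_2^2)$ and $c_4(X)=x_1^2x_2^2$. So
$$s_2(T)=-2c_2(X), \qquad s_2(V)=2s_2(T), $$
$$\int_X s_4(T)=2c_2^2-4c_4, \qquad \int_X s_4(V)=4c_2^2+16c_4. $$
For $F=T$, Eqn.~\eqref{equ on s4} reads
$\frac52\langle\gamma_T\rangle=2c_2^2-4c_4$. Using \eqref{equ on s2s2} and
\eqref{equ on RR}, we get
\begin{align*}
\langle\tr(C_T^2)\rangle=\langle\gamma_T\rangle
&=\frac45(c_2^2-2c_4)=\frac43(432-e), \\
\langle(\tr C_T)^2\rangle=4c_2^2+2\langle\gamma_T\rangle
&=\frac45(7c_2^2-4c_4)=\frac43(3024-e).
\end{align*}

Since $s_2(V)=2s_2(T)$, we have $t^V=2t^T$ in $H^2(X,\Omega_X^2)$. Hence
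$\tr C_V=2\tr C_T$ and $\gamma_V=2\gamma_T$. By \eqref{equ on s4} for $F=V$, we
obtain
\begin{align*}
\langle\tr(C_V^2)\rangle&=\frac13\big(4c_2^2+16c_4+\langle\gamma_T\rangle\big)
=\frac85(c_2^2+3c_4)=\frac{16}{3}(216+e), \\
\langle(\tr C_V)^2\rangle&=\frac{16}{3}(3024-e).
\end{align*}
Finally, $3024-e>0$ by Lemma \ref{lem on betti}, so both traces are non-zero.
\end{proof}

\section{Betti numbers and Chern numbers of 4-folds}

\subsection{Positivity}
We combine the results of the last two sections.

\begin{thm}\label{thm on main ineq}
Any hyperk\"ahler 4-fold satisfies
\begin{equation}\label{equ on main}
(b_3+12)(e+216)\leqslant 6480.
\end{equation}
\end{thm}
\begin{proof}
Apply Theorem \ref{thm on index ineq} to $V$. By Example \ref{exam on V},
Proposition \ref{prop on kappa} and $e\leqslant 324$, it gives
$$\Big(5+\frac{b_3}{2}\Big)(216+e)\leqslant 3024-e. $$
Adding $216+e$ to both sides and multiplying by $2$ yields \eqref{equ on main}.
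\end{proof}

\begin{thm}\label{thm on positivity}
Let $X$ be a hyperk\"ahler 4-fold.
\begin{enumerate}
\item We have $b_3\in\{0,4,8,12\}$. If $b_3=12$, then $b_2=3$.
\item We have $c_4\geqslant 48$ and $c_2^2\geqslant 736$.
\item Equality holds in \eqref{equ on main} if and only if $(b_2,b_3)=(23,0)$ or
$(7,8)$.
\end{enumerate}
In particular, Conjecture \ref{conj} is true for $n=2$.
\end{thm}
\begin{proof}
Put $h=b_3/2=h^1(X,V)$. By Lemma \ref{lem on betti}, we have $e=48+12b_2-6h$. So
\eqref{equ on main} is equivalent to
\begin{equation}\label{equ on phi}
\phi(h)\leqslant 540, \qquad \text{where}\quad \phi(x):=(x+6)(44+2b_2-x).
\end{equation}
The function $\phi$ is concave, and since $b_2\geqslant3$,
$$\phi(7)=\phi(31+2b_2)=13\,(37+2b_2)\geqslant 559. $$
Hence $h$ lies outside the interval $[7,\,31+2b_2]$. But $h\leqslant 31+2b_2$ by
Lemma \ref{lem on betti}, so $h\leqslant 6$. Moreover $h$ is even by Lemma
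\ref{lem on symplectic}. If $h=6$, then \eqref{equ on phi} reads
$38+2b_2\leqslant 45$, which forces $b_2=3$. This proves (1).

From (1) we get $e\geqslant 48+36-36=48$. Then \eqref{equ on RR} gives
$c_2^2=720+e/3\geqslant 736$, which proves (2).

For $h=0,2,4,6$, the equation $\phi(h)=540$ has the solutions
$b_2=23,\,\frac{51}{4},\,7,\,\frac72$ respectively. This proves (3).
\end{proof}

\subsection{Known deformation types}
For the two known deformation types, the quantities in the proof are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|ccccc}
 & $b_2$ & $b_3$ & $e$ & $\kappa(V)$ & $\rk V+h^1(X,V)$ \\ \hline
$\Hilb^2(K3)$ & $23$ & $0$ & $324$ & $1/5$ & $5$ \\
generalized Kummer & $7$ & $8$ & $108$ & $1/9$ & $9$
\end{tabular}
\end{center}
So Theorem \ref{thm on index ineq} is sharp in both cases. By Proposition
\ref{prop on definite}, the class $\xi$ in its proof must vanish. In other words,
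$C_V$ is a multiple of $\bs\cdot\id_V$ on $\Hilb^2(K3)$, and a multiple of
$B+\bs\cdot\id_V$ on the generalized Kummer 4-fold.

\begin{rmk}\label{rmk on guan}
The tangent bundle has $\rk T+h^1(X,T)=b_2+2$. By Proposition
\ref{prop on kappa}, the statement $(b_2+2)\,\kappa(T)\leqslant1$ is equivalent to
$$b_3\leqslant\frac{4(23-b_2)(8-b_2)}{b_2+1}, $$
which is the inequality proved by Guan \cite{Gu}. It is weakest for small $b_2$,
where \eqref{equ on main} gives the largest improvement.
\end{rmk}

\subsection{Possible Betti numbers}
We recall the previous list of candidates.

\begin{thm}\emph{(\cite{Gu})}\label{thm on guan}
For a hyperk\"ahler 4-fold, $b_3$ is divisible by $4$ and one of the following
holds:
\begin{enumerate}
\item $b_2\in\{8,23\}$ and $b_3=0$;
\item $b_2=7$ and $b_3\in\{0,8\}$;
\item $b_2=3,4,5,6$ and $b_3\leqslant 68,60,36,16$ respectively.
\end{enumerate}
\end{thm}

Combining this with Theorem \ref{thm on positivity} (1), we obtain:

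\begin{cor}\label{cor on list}
The pair $(b_2,b_3)$ of a hyperk\"ahler 4-fold is one of the $17$ pairs which
have an entry in the following table. The entry is the Euler characteristic.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|ccccccc}
$b_3\ \backslash\ b_2$ & $3$ & $4$ & $5$ & $6$ & $7$ & $8$ & $23$ \\ \hline
$0$ & $84$ & $96$ & $108$ & $120$ & $132$ & $144$ & $324$ \\
$4$ & $72$ & $84$ & $96$ & $108$ & & & \\
$8$ & $60$ & $72$ & $84$ & $96$ & $108$ & & \\
$12$ & $48$ & & & & & &
\end{tabular}
\end{center}
\end{cor}

\begin{rmk}
If one grants the classification announced in \cite{EMar}, a hyperk\"ahler
4-fold of a new deformation type must have one of the $7$ pairs in the first two
columns. Theorem \ref{thm on guan} alone allows $34$ pairs with $b_2\leqslant4$.
\end{rmk}

\end{document}
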